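\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\g}{\mathrm{g}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\CP}{\mathbf{CP}^2}
\newcommand{\CPb}{\overline{\mathbf{CP}}^2}
\newcommand{\Isom}{\mathsf{Isom}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\Hess}{\operatorname{Hess}}

\title{Einstein metrics with a Killing field on closed $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find obstructions to Einstein metrics on closed $4$-manifolds whose isometry group has dimension at least $1$. If the manifold is simply connected and its intersection form is definite, we show that it is $S^4$ or $\CP$. In particular, no Einstein metric on $\CP\sharp\CP$ or $\CP\sharp\CP\sharp\CP$ has a continuous symmetry. We also prove a Hitchin--Thorpe inequality for every even convex function, and use it to improve the classical inequality for two classes of circle actions.
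\end{abstract}

\maketitle

\section{\textbf{Introduction}}

\noindent Let $\g$ be an \emph{Einstein metric} on a closed oriented $4$-manifold $M$, so that
\[
\operatorname{Ric}(\g)=\lambda\g,\qquad \lambda\in\mathbf{R}.
\]
The Euler characteristic and the signature of $M$ then satisfy the Hitchin--Thorpe inequality $2\chi\ge 3|\tau|$, and the inequality is strict if $\lambda\neq0$ \cite{Hit}. Among the connected sums of copies of $\CP$, this rules out those with four or more summands. Whether $\CP\sharp\CP$ and $\CP\sharp\CP\sharp\CP$ carry Einstein metrics with $\lambda>0$ is a long-standing problem. Both manifolds have many circle actions, so it is natural to look for invariant solutions.

Much is known when the isometry group has dimension at least $2$. Broder \cite{Bro} showed that if $\dim\Isom(M,\g)\ge3$, then $\g$ is locally symmetric or is covered by a multiple of the Page metric. Einstein metrics with a $\mathsf{T}^2$-symmetry and arbitrarily large $b_2$ were subsequently found by Ozuch \cite{Ozu}, Li--Sun \cite{LS}, Broder--Lafuente \cite{BL}, and Chu--Stern \cite{CS}. On $S^4$, such a metric must be round \cite{LS,BL,CD}. Moreover, Li and Sun \cite[Theorem 1.2]{LS} proved that a closed simply connected $4$-manifold with an effective $\mathsf{T}^2$-action has an Einstein metric invariant under some such action if and only if
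\begin{equation}\label{eqn:LS}
\chi\ \ge\ 3|\tau|.
\end{equation}

The remaining case, $\dim\Isom(M,\g)=1$, is singled out in \cite[Remark 2.1]{Bro} as largely unexplored (cf.\ \cite{And,Ses}). The proof of \eqref{eqn:LS} rests on curvature identities that need two commuting Killing fields. To our knowledge, with a single Killing field, no restriction on the manifold has been available beyond the Hitchin--Thorpe inequality and the topological classification of circle actions.

Our main theorem settles the case of definite intersection forms. It makes no assumption on the curvature or on the type of the action. We count the zero form as definite.

\begin{theorem}\label{thm:main}
Let $(M^4,\g)$ be a closed connected oriented Einstein $4$-manifold with $\dim\Isom(M,\g)\ge1$. If the intersection form of $M$ is definite, then $b_2(M)\le1$. If $M$ is also simply connected, then it is diffeomorphic to $S^4$ or $\CP$.
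\end{theorem}

\noindent In particular, any Einstein metric on $\CP\sharp\CP$ or on $\CP\sharp\CP\sharp\CP$ has a finite isometry group. The bound $b_2\le1$ fails without the Killing field, even for $\lambda>0$ (see Remark~\ref{rem:needed}). Together with \cite{LS}, the theorem gives a complete list in low degree.

\begin{corollary}\label{cor:list}
A closed simply connected $4$-manifold with $b_2\le4$ admits an Einstein metric with $\dim\Isom\ge1$ if and only if it is diffeomorphic to one of
\[
S^4,\qquad S^2\times S^2,\qquad \sharp_2(S^2\times S^2),\qquad \CP\sharp k\CPb\ \ (0\le k\le3),\qquad 2\CP\sharp2\CPb .
\]
\end{corollary}

For arbitrary intersection forms, a circle action turns the Hitchin--Thorpe inequality into an infinite family of inequalities. When $\lambda>0$, the fixed set of the action consists of isolated points $x$, with weights $(p_x,q_x)$, and of spheres $\Sigma$, with self-intersection numbers $\Sigma^2$. The \emph{sign} of $x$ is the sign of $p_xq_x$.

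\begin{theorem}\label{thm:convex}
Let $(M^4,\g)$ be a closed connected oriented Einstein $4$-manifold with $\lambda>0$ and an effective isometric circle action. For every smooth even convex function $\varphi:\mathbf{R}\to\mathbf{R}$,
\begin{equation}\label{eqn:I}
I(\varphi)\ :=\ \sum_x\frac{\varphi(p_x+q_x)}{p_xq_x}+\sum_\Sigma\Big((2+\Sigma^2)\,\varphi'(1)-\Sigma^2\,\varphi(1)\Big)\ \ge\ 0 .
\end{equation}
\end{theorem}

\noindent The function $\varphi(t)=t^2$ recovers $2\chi+3\tau\ge0$. Other choices, combined with the method behind Theorem~\ref{thm:main}, improve the slope.

\begin{theorem}\label{thm:HT}
Let $(M^4,\g)$ and the circle action be as in Theorem~\ref{thm:convex}.
\begin{enumerate}
\item[(i)] If all isolated fixed points have the same sign, then $\chi\ge3|\tau|$.
\item[(ii)] If the action is semi-free and $b_2\neq1$, then $\chi\ge2|\tau|+2$.
\end{enumerate}
\end{theorem}

\noindent Part (i) is sharp (see Remark~\ref{rem:sharp}). Part (ii) excludes $a\CP\sharp b\CPb$ whenever $b>3a\ge3$, whereas the Hitchin--Thorpe inequality allows $b\le5a+3$. We do not know whether \eqref{eqn:LS} holds for every circle action (see Question~\ref{q}). In the last section, we show that in the definite case the standard metrics can be recognized from their curvature at one point.

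\begin{theorem}\label{thm:rigid}
Let $(M^4,\g)$ and the circle action be as in Theorem~\ref{thm:convex}, and suppose that $b_+=0$. Then exactly one component $Z$ of the fixed set is not a negative point. If $W^+$ vanishes at some point of $Z$, then $\g$ is homothetic to the round metric on $S^4$ or to the Fubini--Study metric. If $Z$ is a sphere, then
\[
\lambda\operatorname{Area}(Z)\ \le\ 6\pi(2-b_2),
\]
and equality holds only for these two metrics.
\end{theorem}

\noindent The proofs concern the self-dual part $\mu$ of $\dd K^\flat$, where $K$ generates the action. At a fixed point, $|\mu|$ is an integer determined by the weights. In Section~\ref{sec:prelim}, we show that $|\mu|^2$ is a strict subsolution of an elliptic operator whose drift is singular along the fixed set. The decisive point is that the maximum of $|\mu|$ cannot occur at a negative fixed point, nor on a fixed sphere with $\Sigma^2\le-2$. Section~\ref{sec:convex} gives an integral form of the same equation, and Section~\ref{sec:HT} deduces Theorem~\ref{thm:HT}. In Section~\ref{sec:definite}, an arithmetic argument shows that on a definite manifold with $b_2\ge2$, the maximum would occur at a forbidden place.

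Several ingredients are classical. An Einstein metric induces a self-dual connection on $\Lambda^2_+$ \cite{AHS}. Circle-invariant self-dual connections are monopoles \cite{Ati,Bra}, and $\mu$ is the Higgs field of this one. The integral formula is an instance of localization \cite{Bott,AB}. The use of fixed-point data for Einstein metrics goes back to Gibbons--Hawking \cite{GH}, and related divergence identities for complete Ricci-flat metrics appear in \cite{AADNS}. For static metrics, the area bound in Theorem~\ref{thm:rigid} is due to Boucher--Gibbons--Horowitz \cite{BGH}.

Finally, we note that conclusions like that of Theorem~\ref{thm:main} are known under sign conditions on the sectional curvature. See Hsiang--Kleiner \cite{HK} for metrics with a Killing field, Gursky--LeBrun \cite{GL} for Einstein metrics with definite intersection form, and \cite{Che,OAI} for recent developments.

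\section{\textbf{Preliminaries}}\label{sec:prelim}

\noindent Let $(M^4,\g)$ be a closed connected oriented Einstein manifold with a non-zero Killing field. If $\lambda\le0$, the Killing field is parallel by Bochner's theorem. Then $\chi=0$, so $\g$ is flat by the Gauss--Bonnet formula, and $\tau=0$. In this case $M$ is not simply connected, and a definite intersection form has rank zero. Hence, from now on, we assume that $\lambda>0$. Then $\pi_1(M)$ is finite and $b_1(M)=0$. The isometry group is compact, so it contains a circle. We let $K$ be the generator of this effective circle action, normalized to have period $2\pi$, and we set
\[
N:=|K|,\qquad M^\circ:=\{N>0\}.
\]

\subsection{Structure of circle actions}
Around a fixed point, there are oriented normal coordinates $(z,w)\in\mathbf{C}^2$ in which the action is
\begin{equation}\label{eqn:model}
(z,w)\ \longmapsto\ (e^{ipt}z,\,e^{iqt}w).
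\end{equation}
The \emph{weights} $(p,q)$ are coprime integers, defined up to order and a common change of sign. If $pq\ne0$, the fixed point is isolated, and we call it \emph{positive} or \emph{negative} according to the sign of $pq$. Otherwise, we may take $(p,q)=(1,0)$, and the point lies on a totally geodesic fixed surface $\Sigma$. The action orients the normal bundle of $\Sigma$, and hence $\Sigma$ itself. The sum of the odd Betti numbers of the fixed set is at most that of $M$, so $\Sigma$ is a sphere. The fixed set has codimension at least $2$, so $M^\circ$ is connected and dense.

Let $n_+$, $n_-$, and $n_0$ be the numbers of positive points, negative points, and fixed spheres. The Euler characteristic and the signature of $M$ are those of the fixed set \cite{AH,GH}, that is, $\chi=n_++n_-+2n_0$ and $\tau=n_+-n_-$. Equivalently,
\begin{equation}\label{eqn:betti}
1+b_+\ =\ n_++n_0,\qquad 1+b_-\ =\ n_-+n_0 .
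\end{equation}
If $M$ is simply connected, then by the work of Fintushel \cite{Fin} and the Poincar\'e conjecture, it is diffeomorphic to a connected sum of copies of $S^4$, $\CP$, $\CPb$, and $S^2\times S^2$.

We recall one more standard fact.

\begin{lemma}\label{lem:pairing}
Let $m\ge2$. The isolated fixed points having $\pm m$ as a weight can be divided into pairs whose weights are $(m,r)$ and $(m,r')$, with $r+r'\equiv0 \pmod m$.
\end{lemma}

\begin{proof}
Such a point lies on a closed connected surface $S$ in the fixed set of $\mathbf{Z}_m$. The circle acts non-trivially on $S$ with a fixed point, so $S$ is $S^2$ or $\mathbf{RP}^2$. If $m\ge3$, then $\mathbf{Z}_m$ orients the normal bundle, and $S$ is orientable. If $m=2$ and $S=\mathbf{RP}^2$, then some point of $S$ has isotropy $\mathbf{Z}_4$, with a generator acting on the tangent plane of $S$ by a reflection. Its square is $-\mathrm{Id}$ on the normal plane, so it acts there by a rotation. It would then reverse the orientation of $M$, which is impossible.

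Thus $S$ is a sphere, and it contains exactly two fixed points. For a fixed orientation of $S$, their tangential weights are $m$ and $-m$. Their normal weights are congruent modulo $m$, since $\mathbf{Z}_m$ acts on every normal plane of $S$ by the same character.
\end{proof}

\subsection{Self-dual $2$-forms and the Killing field}
For an oriented orthonormal coframe $e^0,\dots,e^3$, set $\Omega_i:=e^0\wedge e^i+e^j\wedge e^k$, with $(i,j,k)$ cyclic. We give $\Lambda^2_+$ the inner product for which the $\Omega_i$ are orthonormal. Let $\mathfrak{R}$ be the curvature operator, normalized to be the identity on the unit sphere. Since $\g$ is Einstein, $\mathfrak{R}$ preserves $\Lambda^2_\pm$, and
\[
R\ :=\ \mathfrak{R}|_{\Lambda^2_+}\ =\ W^++\tfrac{\lambda}{3}\,\mathrm{Id},\qquad \operatorname{tr}R=\lambda,\qquad |R|^2:=\operatorname{tr}(R^2)=|W^+|^2+\tfrac{\lambda^2}{3}.
\]
We also regard $R$ as a self-dual $2$-form with values in $\Lambda_+^2$, namely $F:=\sum_i\Omega_i\otimes R\Omega_i$. The Bianchi identity gives $\dd^\nabla F=0$, and by self-duality $F$ is also divergence-free. Define
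\[
\mu\ :=\ (\dd K^\flat)^+,\qquad u\ :=\ |\mu| .
\]
Every Killing field satisfies $\nabla_X\dd K^\flat=2\mathfrak{R}(K^\flat\wedge X^\flat)$. The self-dual part of this identity is
\begin{equation}\label{eqn:monopole}
\nabla\mu\ =\ \iota_KF .
\end{equation}
On $M^\circ$, we use frames with $K=Ne_0$. Then \eqref{eqn:monopole} reads
\begin{equation}\label{eqn:frame}
\nabla_{e_0}\mu=0,\qquad \nabla_{e_i}\mu=N\,R\Omega_i,\qquad i=1,2,3 .
\end{equation}
Since $R$ is symmetric, $\dd\mu=N\sum_ie^i\wedge R\Omega_i=\lambda N\,e^1\wedge e^2\wedge e^3$. As $\mu$ is invariant under the action, it follows that $\dd\iota_K\mu=-\iota_K\dd\mu=0$. Because $b_1(M)=0$, there is a smooth function $E$ on $M$, the \emph{Ernst potential}, satisfying the first of the equations
\begin{equation}\label{eqn:gradients}
\dd E\ =\ -\iota_K\mu,\qquad \dd(u^2)\ =\ 2\,\iota_K(R\mu).
\end{equation}
The second follows from \eqref{eqn:frame}. On $M^\circ$, consider the elliptic operator
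\[
\cL f\ :=\ \Delta f-\frac{2}{N^2}\,\g(\nabla E,\nabla f),\qquad \Delta:=\operatorname{div}\nabla .
\]

\begin{lemma}\label{lem:equations}
On $M^\circ$, we have
\begin{equation}\label{eqn:L}
|\nabla E|^2=N^2u^2,\qquad \cL E=-\lambda N^2,\qquad \cL(u^2)=2N^2|R|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ and $\zeta$ be sections of $\Lambda^2_+$. Since $\iota_K\Omega_i=Ne^i$ and $\dd K^\flat=\sum_ae^a\wedge\nabla_{e_a}K^\flat$, we have
\begin{equation}\label{eqn:div}
\g(\iota_K\xi,\iota_K\zeta)=N^2\langle\xi,\zeta\rangle,\qquad
\operatorname{div}(\iota_K\xi)=\sum_a(\nabla_{e_a}\xi)(K,e_a)-2\langle\xi,\mu\rangle .
\end{equation}
For $\xi=\mu$, the sum in \eqref{eqn:div} equals $N^2\operatorname{tr}R$ by \eqref{eqn:frame}. For $\xi=R\mu$, the terms containing $\nabla R$ cancel because $F$ is divergence-free, and the sum equals $N^2\operatorname{tr}(R^2)$. Hence \eqref{eqn:gradients} gives
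\begin{align*}
\Delta E&=2u^2-\lambda N^2, & |\nabla E|^2&=N^2u^2,\\
\Delta(u^2)&=2N^2|R|^2-4\langle R\mu,\mu\rangle, & \g(\nabla E,\nabla (u^2))&=-2N^2\langle R\mu,\mu\rangle .
\end{align*}
These imply \eqref{eqn:L}.
\end{proof}

\subsection{Behavior at the fixed set}
Let $x$ be a fixed point with coordinates as in \eqref{eqn:model}, and let $r$ be the distance from $x$. Choose the frame at $x$ so that $\Omega_1$ is the standard K\"ahler form of $\mathbf{C}^2$. Then $\mu(x)=(p+q)\Omega_1$. In particular,
\begin{equation}\label{eqn:values}
u=|p+q|\ \text{ at an isolated fixed point},\qquad u=1\ \text{ on a fixed sphere}.
\end{equation}
By \eqref{eqn:gradients}, the function $E$ is constant on each component of the fixed set, and
\begin{equation}\label{eqn:E-expansion}
E\ =\ E(x)+\tfrac12(p+q)\big(p|z|^2+q|w|^2\big)+O(r^3).
\end{equation}
If $p+q\ne0$, the circle acts on the fiber of $\Lambda^2_+$ at $x$ by non-trivial rotations about $\Omega_1$. These commute with $R$, so $R\Omega_1=a(x)\Omega_1$ for some $a(x)\in\mathbf{R}$. Then \eqref{eqn:gradients} gives
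\begin{equation}\label{eqn:u-expansion}
u^2\ =\ u(x)^2-2a(x)\big(E-E(x)\big)+O(r^3).
\end{equation}
If $p+q=0$, then $\mu(x)=0$, and \eqref{eqn:monopole} gives $u=O(r^2)$.

Suppose that $x$ lies on a fixed sphere $\Sigma$, with tangent plane spanned by $e_2,e_3$. Since $\mathfrak{R}$ preserves $\Lambda^2_\pm$,
\[
a(x)\ =\ \mathfrak{R}(e^2\wedge e^3)(e_2,e_3)+\mathfrak{R}(e^2\wedge e^3)(e_0,e_1).
\]
As $\Sigma$ is totally geodesic, these two terms are the curvatures of its tangent and normal bundles. Therefore,
\begin{equation}\label{eqn:adjunction}
\int_\Sigma a\ =\ 2\pi\,(2+\Sigma^2).
\end{equation}

\subsection{A maximum principle}
The following lemma is the main analytic step. The value $c=\lambda/3$ is needed only in Section~\ref{sec:rigid}.

\begin{lemma}\label{lem:max}
Let $c\in\{0,\lambda/3\}$ and $f:=u^2+2cE$. If $c=\lambda/3$, assume that $W^+\not\equiv0$. Then every point $x$ at which $f$ attains its maximum is a positive fixed point or lies on a fixed sphere, and $a(x)>c$.
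\end{lemma}

\begin{proof}
By \eqref{eqn:L}, we have $\cL f=2N^2(|R|^2-c\lambda)$. This is non-negative and not identically zero, so $f$ is not constant. Since $M^\circ$ is connected, the strong maximum principle gives
\begin{equation}\label{eqn:strict}
f\ <\ \max_Mf\qquad\text{on }M^\circ .
\end{equation}
Thus $x$ is a fixed point.

\vspace{0.2cm}

\noindent\emph{Claim.} The point $x$ is not negative.

\begin{proof}[Proof of Claim]
Suppose that $pq<0$. If $p+q\ne0$, then the Hessian of $E$ at $x$ is indefinite by \eqref{eqn:E-expansion}. The Hessian of $f$ at $x$ is a multiple of it by \eqref{eqn:u-expansion}, and is negative semi-definite, so it vanishes. If $p+q=0$, the Hessians of $E$ and $u^2$ both vanish at $x$. In either case,
\begin{equation}\label{eqn:flat}
f\ =\ f(x)+O(r^3).
\end{equation}

On a small closed ball $B$ about $x$, set $h:=E(x)-E$ if $p+q\neq0$, and $h:=r^2$ if $p+q=0$. Then $h$ and $\dd h$ vanish at $x$, and the Hessian of $h$ at $x$ has a positive eigenvalue. Moreover, $\cL h>0$ on $B\setminus\{x\}$. In the first case this holds because $\cL h=\lambda N^2$. In the second case $|\nabla E|/N^2=u/N=O(r)$, so $\cL h=8+O(r^2)$.

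By \eqref{eqn:strict}, we can choose $\varepsilon>0$ with $f+\varepsilon h<f(x)$ on $\partial B$. By \eqref{eqn:flat}, the function $f+\varepsilon h$ exceeds $f(x)$ at some points near $x$. So its maximum over $B$ is attained at an interior point other than $x$. This is impossible, since $\cL(f+\varepsilon h)>0$ at such a point.
\end{proof}

\noindent Let $Z$ be the component of the fixed set containing $x$. By the Claim, it is a positive point or a sphere. Set $\widetilde E:=E-E(x)$. By \eqref{eqn:E-expansion}, there is a closed tubular neighborhood $U$ of $Z$, containing no other fixed points, such that $\widetilde E>0$ on $U\setminus Z$. For $h:=\widetilde E+\widetilde E^{3/2}$, the equations \eqref{eqn:L} give
\[
\cL h\ =\ N^2\Big(\tfrac34u^2\widetilde E^{-1/2}-\lambda-\tfrac32\lambda\widetilde E^{1/2}\Big).
\]
Since $u\ge1$ on $Z$, we can shrink $U$ so that $\cL h>0$ on $U\setminus Z$. By \eqref{eqn:strict}, there is $\varepsilon>0$ with $f+\varepsilon h\le f(x)$ on $\partial U$, and equality holds on $Z$. The function $f+\varepsilon h$ has no local maximum in the interior of $U\setminus Z$. Hence $f\le f(x)-\varepsilon\widetilde E$ on $U$. On the other hand, \eqref{eqn:u-expansion} gives $f=f(x)-2(a(x)-c)\widetilde E+O(r^3)$. Comparing the two along a geodesic normal to $Z$ at $x$, we obtain $2(a(x)-c)\ge\varepsilon$.
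\end{proof}

\section{\textbf{A family of Hitchin--Thorpe inequalities}}\label{sec:convex}

\noindent Where $u>0$, write $\hat\mu:=\mu/u$. Theorem~\ref{thm:convex} follows from the next identity, because an even convex function satisfies $\varphi''\ge0$ and $\varphi'(u)/u\ge0$.

\begin{theorem}\label{thm:identity}
For every smooth even function $\varphi$, the sum $I(\varphi)$ in \eqref{eqn:I} is given by
\begin{equation}\label{eqn:identity}
I(\varphi)\ =\ \frac{1}{4\pi^2}\int_M\Big(\varphi''(u)\,|R\hat\mu|^2+\frac{\varphi'(u)}{u}\big(|R|^2-|R\hat\mu|^2\big)\Big)\dvol .
\end{equation}
Where $u=0$, the integrand is understood to be $\varphi''(0)|R|^2$.
\end{theorem}

\begin{proof}
The function $\Phi(\xi):=\varphi(|\xi|)$ on $\Lambda^2_+$ is smooth and invariant under parallel transport. Using its first and second derivatives along the fibers, define the circle-invariant forms
\[
\eta\ :=\ (D\Phi)_\mu(F),\qquad \nu\ :=\ \tfrac12(D^2\Phi)_\mu(F\wedge F),
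\]
of degrees $2$ and $4$. Since $\Omega_i\wedge\Omega_j=2\delta_{ij}\dvol$, we have $\nu=\sum_i(D^2\Phi)_\mu(R\Omega_i,R\Omega_i)\dvol$. This is the form under the integral sign in \eqref{eqn:identity}. From \eqref{eqn:monopole} and $\dd^\nabla F=0$, we get
\begin{equation}\label{eqn:equivariant}
\dd\big(\varphi(u)\big)=\iota_K\eta,\qquad \dd\eta=(D^2\Phi)_\mu(\iota_KF\wedge F)=\iota_K\nu .
\end{equation}

Choose an invariant $1$-form $\theta$ on $M^\circ$ with $\theta(K)=1$. Near each component of the fixed set, take it to be pulled back from the unit normal bundle by radial projection. We claim that
\begin{equation}\label{eqn:exact}
\nu\ =\ -\dd\big(\theta\wedge\eta+\varphi(u)\,\theta\wedge\dd\theta\big)\qquad\text{on }M^\circ .
\end{equation}
Both sides have top degree, so it is enough to compare their contractions with $K$. Since $\iota_K\dd\theta=0$, the equations \eqref{eqn:equivariant} give
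\[
\iota_K\dd(\theta\wedge\eta)=\dd\theta\wedge\dd\big(\varphi(u)\big)-\iota_K\nu,\qquad
\iota_K\dd\big(\varphi(u)\,\theta\wedge\dd\theta\big)=-\dd\big(\varphi(u)\big)\wedge\dd\theta ,
\]
which proves \eqref{eqn:exact}.

For a component $Z$ of the fixed set, let $S_\varepsilon(Z)$ be the oriented boundary of its $\varepsilon$-neighborhood. By Stokes' theorem,
\[
\int_M\nu\ =\ \sum_Z\ \lim_{\varepsilon\to0}\int_{S_\varepsilon(Z)}\big(\theta\wedge\eta+\varphi(u)\,\theta\wedge\dd\theta\big).
\]
If $Z$ is a point with weights $(p,q)$, the integral of $\theta\wedge\eta$ is $O(\varepsilon^2)$, and that of $\theta\wedge\dd\theta$ is $4\pi^2/(pq)$. By \eqref{eqn:values}, the point contributes $4\pi^2\varphi(p+q)/(pq)$. If $Z$ is a sphere $\Sigma$, the integral of $\theta\wedge\dd\theta$ is $-4\pi^2\Sigma^2$. By \eqref{eqn:adjunction}, the integral of $\theta\wedge\eta$ tends to
\[
2\pi\int_\Sigma\eta\ =\ 2\pi\varphi'(1)\int_\Sigma a\ =\ 4\pi^2(2+\Sigma^2)\,\varphi'(1).
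\]
Adding these contributions gives $\int_M\nu=4\pi^2I(\varphi)$.
\end{proof}

\noindent For $\varphi(t)=t^2$, the right side of \eqref{eqn:identity} is the Chern--Weil integral for $2\chi+3\tau$. For $\varphi\equiv1$, we recover the classical relation
\begin{equation}\label{eqn:charge}
\sum_x\frac{1}{p_xq_x}\ =\ \sum_\Sigma\Sigma^2 .
\end{equation}

\section{\textbf{Improved inequalities for $\chi$ and $\tau$}}\label{sec:HT}

\subsection{Fixed points of one sign}
After reversing the orientation if necessary, part (i) of Theorem~\ref{thm:HT} is contained in the following statement.

\begin{theorem}\label{thm:one-sign}
Suppose that there are no positive fixed points. Then every isolated fixed point has weights $(1,-1)$, every fixed sphere has $\Sigma^2\ge-1$, and
\[
n_-\ =\ -\sum_\Sigma\Sigma^2\ \le\ n_0 .
\]
In particular, $\chi\ge3|\tau|$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:max} with $c=0$. The maximum of $u$ is attained only on fixed spheres, so it equals $1$ by \eqref{eqn:values}. At an isolated fixed point we therefore have $|p+q|<1$. Since the weights are coprime integers, they are $(1,-1)$.

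Since $u=1$ on every fixed sphere, all points of all these spheres are maxima. Hence $a>0$ on each of them, and \eqref{eqn:adjunction} gives $\Sigma^2\ge-1$. Now \eqref{eqn:charge} reads $n_-=-\sum\Sigma^2$, which is at most $n_0$. Finally, $|\tau|=n_-$ and $\chi=n_-+2n_0\ge3n_-$.
\end{proof}

\begin{remark}\label{rem:sharp}
Equality holds for the Fubini--Study metric and a circle fixing a line. It also holds for arbitrarily large $\chi$. Indeed, let $A$, $B$, and $C=A+B$ be circles in $\mathsf{T}^2$, with $A,B$ a basis. In the proof of \cite[Theorem 1.2]{LS}, an invariant Einstein metric is obtained for every $\mathsf{T}^2$-action whose orbit polygon has its edges labeled by these three circles. For the cyclic word $(ABC)^k$, the circle $A$ fixes $k$ spheres and $k$ points of the same sign. Thus $\chi=3k$ and $|\tau|=k$.
\end{remark}

\subsection{Semi-free actions}
The isolated fixed points of a semi-free action have weights $(1,\pm1)$. This is the only property needed for part (ii) of Theorem~\ref{thm:HT}.

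\begin{theorem}\label{thm:semi-free}
Suppose that every isolated fixed point has weights $(1,1)$ or $(1,-1)$, and that $b_2\ne1$. Then $\chi\ge2|\tau|+2$.
\end{theorem}

\begin{proof}
We have $\chi=b_2+2$ and $b_2\equiv\tau\pmod 2$, so the statement is immediate if $|\tau|\le1$. Otherwise, orient $M$ so that $\tau\le-2$. If $n_+=0$, then Theorem~\ref{thm:one-sign} gives $\chi\ge3|\tau|\ge2|\tau|+2$.

Assume that $n_+\ge1$. Since $u=2$ at a positive point, the open set $\{u>1\}$ is non-empty. By \eqref{eqn:charge}, we have $\tau=n_+-n_-=\sum\Sigma^2$. Hence
\[
\chi+2\tau\ =\ n_++J,\qquad J:=n_++\sum_\Sigma(2+\Sigma^2),
\]
and it remains to show that the integer $J$ is positive.

For $0<k<1$, let $\varphi_k$ be an even convex smoothing of $\max(|t|-k,0)$ that agrees with it near $t=0$ and for $|t|\ge(1+k)/2$. Then \eqref{eqn:identity} gives
\[
(2-k)\,n_++\sum_\Sigma(2+k\Sigma^2)\ =\ I(\varphi_k)\ \ge\ \frac1{4\pi^2}\int_{\{u>1\}}\frac{|R|^2-|R\hat\mu|^2}{u}\dvol .
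\]
The left side tends to $J$ as $k\to1$. So we are done unless the integral vanishes. In that case, $R$ annihilates $\mu^\perp$ on $\{u>1\}$, and since $\operatorname{tr}R=\lambda$, we have $u^2R=\lambda\,\mu\otimes\mu$ there. Einstein metrics are real analytic \cite[Theorem 5.26]{Bes}, and so are their Killing fields. Hence this identity holds on all of $M$. It gives $a=\lambda$ on every fixed sphere, so $2+\Sigma^2>0$ by \eqref{eqn:adjunction}. Thus $J\ge n_+>0$ in this case as well.
\end{proof}

\section{\textbf{Definite intersection forms}}\label{sec:definite}

\noindent We now prove Theorem~\ref{thm:main}. Orient $M$ so that $b_+=0$. By \eqref{eqn:betti}, we have $n_++n_0=1$, and there are two cases.

\subsection{Actions with a fixed sphere}\label{subsec:sphere}
Suppose that $n_0=1$ and $n_+=0$, and let $\Sigma$ be the fixed sphere. Then \eqref{eqn:betti} and Theorem~\ref{thm:one-sign} give
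\begin{equation}\label{eqn:b2}
b_2\ =\ n_-\ =\ -\Sigma^2\ \le\ 1 .
\end{equation}

\subsection{Actions with isolated fixed points}
Suppose that $n_0=0$ and $n_+=1$. Then $b_2=n_--1$. Let $(p,q)$ be the weights of the positive point, with $p\ge q\ge1$. We record a negative point with weights $(k,-\ell)$, where $k,\ell\geq 1$, as the unordered pair $\{k,\ell\}$. The value of $u$ at this point is $|k-\ell|$.

The negative points thus form a finite list of pairs of coprime positive integers, possibly with repetitions. By \eqref{eqn:charge} and Lemma~\ref{lem:pairing}, this list has two properties.
\begin{enumerate}
\item[(a)] The sum of $1/(k\ell)$ over the list is $1/(pq)$.
\item[(b)] Let $m\ge2$. If $\{p,q\}=\{m,r\}$, then one entry $\{m,k\}$ with $k\equiv r\pmod m$ can be set aside. In all cases, the remaining entries that contain $m$ can be divided into couples $\{m,k\}$, $\{m,\ell\}$ with $k+\ell\equiv0\pmod m$.
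\end{enumerate}
We say that a list is \emph{split} when one entry $\{k,\ell\}$ is replaced by the two entries $\{k,k+\ell\}$ and $\{k+\ell,\ell\}$. This is the effect of an equivariant blow-up. The next lemma is a special case of the known description of fixed-point data in dimension $4$ (see \cite{Jang}); we include the short proof.

\begin{lemma}\label{lem:split}
A list of $n$ pairs satisfying (a) and (b) is obtained from the single pair $\{p,q\}$ by $n-1$ splittings.
\end{lemma}

\begin{proof}
We use induction on $n$. Let $m$ be the largest integer in the list.

Suppose that $m\le p$. If $p=1$, every entry is $\{1,1\}=\{p,q\}$. If $p\ge2$, then (b) provides an entry $\{p,k\}$ with $k\equiv q\pmod p$. By coprimality, $k$ and $q$ are both less than $p$, so $k=q$. In either case the list contains $\{p,q\}$, and (a) shows that it contains nothing else.

Suppose that $m>p$. By (b), there is a couple $\{m,k\}$, $\{m,\ell\}$ with $k+\ell\equiv0\pmod m$. Since $k,\ell<m$, we have $k+\ell=m$. Replace these two entries by the coprime pair $\{k,\ell\}$. Property (a) is preserved because
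\[
\frac1{km}+\frac1{m\ell}\ =\ \frac1{k\ell}.
\]
Property (b) is preserved because $m\equiv\ell\pmod k$ and $m\equiv k\pmod\ell$. The new list has $n-1$ entries, and the old one is obtained from it by a splitting.
\end{proof}

\begin{theorem}\label{thm:isolated}
If $b_+=0$ and all fixed points are isolated, then $b_2\le1$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:max} with $c=0$, the function $u$ attains its maximum only at the positive point. Hence every entry $\{k,\ell\}$ of the list satisfies
\begin{equation}\label{eqn:bound}
|k-\ell|\ <\ p+q .
\end{equation}
Suppose that $b_2\ge2$. Then $n_-\ge3$, so by Lemma~\ref{lem:split} the list arises from at least two splittings. The first produces $\{p,p+q\}$ and $\{p+q,q\}$. From then on, every entry contains an integer that is at least $p+q$. The last splitting is therefore applied to an entry $\{k,\ell\}$ with $\ell\ge p+q$. The final list contains $\{k,k+\ell\}$, and this contradicts \eqref{eqn:bound}.
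\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:list}]
The case $\lambda\le0$ was treated at the start of Section~\ref{sec:prelim}. For $\lambda>0$, the bound $b_2\le1$ is \eqref{eqn:b2} and Theorem~\ref{thm:isolated}. If $M$ is simply connected, it is a connected sum of copies of $S^4$, $\CP$, $\CPb$, and $S^2\times S^2$, so it is diffeomorphic to $S^4$ or $\CP$.

The manifolds listed in Corollary~\ref{cor:list} are $S^4$, $\CP$, and the indefinite connected sums of this kind with $b_2\le4$. Each of them has an effective $\mathsf{T}^2$-action and satisfies \eqref{eqn:LS}. So each carries an Einstein metric with $\dim\Isom\ge2$ by \cite[Theorem 1.2]{LS}.
\end{proof}

\begin{remark}\label{rem:needed}
The Killing field cannot be omitted from Theorem~\ref{thm:main} (cf.\ \cite{GL}). Consider the del Pezzo surface $\{\sum z_j^2=\sum c_jz_j^2=0\}\subset\mathbf{CP}^4$, where the $c_j$ are distinct real numbers. It has a K\"ahler--Einstein metric \cite{Tian}, which is unique up to scale and hence invariant under complex conjugation. Conjugation acts freely, and the quotient is an oriented Einstein manifold with $\lambda>0$, $\chi=4$, and $\tau=-2$. Its intersection form is definite of rank $2$.
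\end{remark}

\noindent Lemma~\ref{lem:max} controls only those components of the fixed set on which $u$ is largest. This is enough when $b_+=0$, but for general actions it gives no information at the lower levels. We therefore leave the following open.

\begin{question}\label{q}
Does every closed oriented Einstein $4$-manifold with $\dim\Isom\ge1$ satisfy $\chi\ge3|\tau|$?
\end{question}

\noindent The first undecided simply connected case is $\CP\sharp4\CPb$. By Theorem~\ref{thm:HT}, an isometric circle action for an Einstein metric on this manifold could not be semi-free, and would have isolated fixed points of both signs.

\section{\textbf{Rigidity of the round and Fubini--Study metrics}}\label{sec:rigid}

\noindent We use Hitchin's theorem that a closed half conformally flat Einstein $4$-manifold with $\lambda>0$ is homothetic to the round sphere or to $\CP$ with the Fubini--Study metric \cite[Theorem 13.30]{Bes}.

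\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The existence and uniqueness of $Z$ follow from \eqref{eqn:betti}. If $W^+\equiv0$, then $\g$ is one of the two standard metrics, and $a=\lambda/3$ on $Z$.

Suppose that $W^+\not\equiv0$, and apply Lemma~\ref{lem:max} with $c=\lambda/3$. The maximum of $f$ is attained on $Z$, and $f$ is constant on $Z$. Hence
\[
\langle W^+\hat\mu,\hat\mu\rangle\ =\ a-\tfrac\lambda3\ >\ 0
\]
at every point of $Z$. In particular, $W^+$ vanishes nowhere on $Z$.

Finally, let $Z$ be a sphere. In both cases, \eqref{eqn:adjunction} and \eqref{eqn:b2} give
\[
\tfrac\lambda3\operatorname{Area}(Z)\ \le\ \int_Za\ =\ 2\pi(2-b_2),
\]
and equality holds exactly when $W^+\equiv0$.
\end{proof}

\end{document}
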